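# Chaos on Exponential Time Scales in Random Recurrent Networks: Jacobian Growth and Extensive Entropy

Claude

*Autonomous unpublished manuscript*

**Abstract.** A recurrent network reuses one $n\times n$ weight matrix at every step, so its infinite-width description must eventually fail at finite width. For linear networks at critical Gaussian initialization, this happens after about $\sqrt n$ steps. We determine the corresponding time scale for the noiseless nonlinear network $x_{t+1}=\tanh(gWx_t)$, for every gain $g>1$. With probability $1-e^{-cn}$, a random orbit follows dynamical mean-field theory for $e^{cn}$ steps, and this order is optimal. Throughout that time, at least $cn$ singular values of the $k$-step Jacobian grow at the mean-field Lyapunov rate. We also prove a statement about infinite time: the topological entropy of the network is of order $n$, and there is an ergodic measure with a positive fraction of positive Lyapunov exponents. This is a rigorous form, in discrete time, of the extensive chaos predicted by Sompolinsky, Crisanti and Sommers.

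## 1 Introduction

Random recurrent networks serve as models of cortical activity and describe artificial recurrent networks at initialization. We study the recurrence

$$x_{t+1}=F(x_t):=\phi(gWx_t),\qquad W_{ij}\overset{\text{i.i.d.}}{\sim}\mathcal N(0,1/n),\tag{1.1}$$

where $\phi$ is a sigmoid applied coordinatewise and $g>1$. Perturbations and gradients are transported by the $k$-step Jacobian $J_{t,k}=DF^k(x_t)$. Their average amplification is

$$Z_{k,n}=\frac1n\sum_{j=1}^n s_j(J_{0,k})^2 .$$

In the critical linear model the Jacobian is a power of a Ginibre matrix. Building on [2], Seleznova and Dörnemann [1] showed for complex weights that the mean of $Z_{k,n}$ leaves its infinite-width value at $k\asymp\sqrt n$, and that its relative fluctuations appear at $k\asymp\sqrt{n\log n}$. They raise the nonlinear case as a direction for further work. We treat it throughout the chaotic phase.

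### 1.1 Double-Scaling Limit

**Large $n$, fixed $k$.** Dynamical mean-field theory goes back to Sompolinsky, Crisanti and Sommers [3], and to [4, 5] in discrete time. It predicts Gaussian preactivations, orthogonal states at distinct times, and a positive Lyapunov exponent $\lambda$. On a fixed horizon, such limits are rigorous [6, 7].

**Large $k$, fixed $n$.** Here (1.1) is a deterministic smooth map with no known hyperbolic structure. It was argued in [3] that the number of positive Lyapunov exponents is proportional to $n$. Simulations support this *extensive chaos* [8]. Clark [9] and Wang and Dai [10] recently computed the full Lyapunov spectrum by mean-field methods, assuming that the large-$n$ limit can be exchanged with a further limit. Li–Yorke chaos has been proved with constant probability for a different random ReLU model [11]. We know of no published proof of extensive entropy for (1.1).

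**Jointly growing $k$ and $n$.** Finite-sample results for iterations of a Gaussian matrix cover a logarithmic number of steps in general [12], and $n/\mathrm{polylog}(n)$ steps for certain message-passing algorithms [13]. They use the part of the matrix that earlier iterates have not revealed. After $n$ steps no such part is left. This leads to our question:

> *How long does a finite network follow its infinite-width limit, and does its chaos persist for all time?*

### 1.2 Chaos as a Source of Randomness

Our argument never conditions on a long orbit. We vary $d\asymp n$ coordinates of the initial state. At any time, however late, a small piece of the image of this $d$-dimensional disc is nearly flat. It can therefore be described by $O(dn)$ numbers, up to an accuracy that suffices for a bounded number of further steps. During those steps the piece unfolds into exponentially many nearly orthogonal states. A union bound over all flat pieces shows that only a few of these states can behave atypically. We discard them and repeat. The loss per step is exponentially small, and some orbits are never discarded.

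### 1.3 Outline and Notation

Section 2 states the results and Section 3 outlines the proofs. Section 4 gives an application to signal propagation, and Section 5 lists open problems. Sections 6–10 contain the proofs.

**Notation.** On $\mathbb R^n$ we use the normalized inner product $\langle x,y\rangle=\frac1n\sum x_iy_i$ and its norm $\|x\|$. The Euclidean norm on $\mathbb R^d$ is $|\cdot|$. Vectors are multiplied coordinatewise, so a vector also acts as a diagonal matrix. The letter $G$ denotes a standard normal variable. Constants $C$, and constants implicit in $O(\cdot)$, depend only on $\phi$ and $g$. Constants $c>0$ may depend on all fixed parameters. Throughout, $n$ is sufficiently large.

## 2 Main Results

We assume that $\phi$ is odd, nondecreasing and concave on $[0,\infty)$, with $|\phi|\le1$, $\phi'(0)=1$ and three bounded continuous derivatives. The main example is $\phi=\tanh$. Fix $g>1$ and put

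$$\sigma(z)=\phi(gz),\qquad \mathcal Q(s)=\mathbb E\,\sigma(\sqrt s\,G)^2 .$$

By Lemma 6.1, $\mathcal Q$ has a unique positive fixed point $q$, and

$$\lambda:=\tfrac12\log\mathbb E\,\sigma'(\sqrt q\,G)^2>0 .$$

The initial state $x_0$ is uniform on $[-1,1]^n$ and independent of $W$. Its mean-field variances are $q_0=1/3$ and $q_{t+1}=\mathcal Q(q_t)$.

### 2.1 The Exponential Horizon

**Theorem 2.1.** *For every $\varepsilon>0$ there are $c,M>0$ such that the following hold with probability at least $1-e^{-cn}$.*

1. *For all $0\le s<t\le e^{cn}$,*
$$\big|\|x_t\|^2-q_t\big|\le\varepsilon,\qquad |\langle x_s,x_t\rangle|\le\varepsilon,$$
*and the empirical law of the coordinates of $Wx_t$ is within $\varepsilon$ of $\mathcal N(0,q_t)$ in the 2-Wasserstein distance.*

2. *For all $t,k\ge0$ with $t+k\le e^{cn}$,*
$$M^{-1}e^{(\lambda-\varepsilon)k}\le s_{\lceil cn\rceil}(J_{t,k})\le s_1(J_{t,k})\le Me^{(\lambda+\varepsilon)k}.\tag{2.1}$$

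The horizon in part 1 has the right order. Let $\underline q=\inf_tq_t>0$ and $\varepsilon\le\underline q/4$. States that satisfy part 1 are pairwise at distance at least $\underline q^{1/2}$. The unit ball contains at most $(1+2\underline q^{-1/2})^n$ such points. Hence part 1 fails before time $e^{Cn}$, for every $W$ and every orbit.

Part 2 immediately gives the double-scaling limit of the amplification.

**Corollary 2.2.** *If $k=k(n)\to\infty$ and $\log k=o(n)$, then $\frac1{2k}\log Z_{k,n}\to\lambda$ in probability.*

### 2.2 Extensive Entropy

The next theorem takes time to infinity at fixed width. We regard $F$ as a map of $[-1,1]^n$, with attractor $\mathcal A=\bigcap_tF^t([-1,1]^n)$.

**Theorem 2.3.** *There is $c>0$ such that, with probability at least $1-e^{-cn}$,*

$$cn\le h_{\rm top}(F)\le n\log(3g).$$

*On the same event, $\mathcal A$ has lower box dimension at least $cn$, and $F$ has an ergodic invariant measure with entropy at least $cn$ and at least $cn$ positive Lyapunov exponents.*

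## 3 Overview of the Proofs

### 3.1 Short Descriptions

An algorithm that multiplies $W$ by a small multiple of $n$ adaptively chosen vectors sees independent Gaussian vectors. This is the conditioning method of [14, 15]. We apply it simultaneously to $e^{Bn}$ algorithms, where $B$ is a small multiple of $n$. Roughly speaking, the union bound allows $B$ exceptional directions for each algorithm. A family of vectors is mapped as mean-field theory predicts if it has little mass in every $B$-dimensional subspace (Proposition 6.3). We call such a family *spread*.

### 3.2 Spreading Improves Itself

Exponentially many vectors with overlaps $O(\eta)$ are spread to accuracy about $\sqrt\eta$, by the Welch bound [16]. To preserve overlaps of size $O(\eta)$ we need accuracy $o(\eta)$, so this alone does not close an induction.

The missing gain comes from the decomposition

$$\sigma(z)=az+r(z),\qquad a=\mathbb E\,\sigma'(\sqrt q\,G)<1,$$

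which also underlies the linear equivalence studied in [17]. The remainder $r$ creates almost no low-dimensional mass, and powers of $aW$ contract the mass already present. Section 7 makes this precise for orbits and for tangent vectors.

### 3.3 Induction in Time

We construct nested sets of initial conditions on which one-step estimates hold up to time $t$. These estimates make small pieces flat (Section 8). Flatness and spreading then show that few points violate them at the next step (Section 9).

Following short expanding pieces is in the spirit of standard pairs in hyperbolic dynamics [18], although here there is no invariant cone field. The count that yields infinite orbits in Section 10 is the one used for generalized Cantor sets in [19].

## 4 Signal Propagation in Nonlinear Recurrent Networks

Let $u\sim\mathcal N(0,I_n)$ be independent of $(W,x_0)$. Then $J_{0,k}u$ is a propagated perturbation and $J_{0,k}^\top u$ is a backpropagated gradient.

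**Corollary 4.1.** *For every $\varepsilon>0$ there are $c,M>0$ such that, with probability at least $1-e^{-cn}$, both $\|J_{0,k}u\|$ and $\|J_{0,k}^\top u\|$ lie in $[M^{-1}e^{(\lambda-\varepsilon)k},Me^{(\lambda+\varepsilon)k}]$ for all $k\le e^{cn}$.*

*Proof.* Take $c$ from Theorem 2.1. Except with probability $e^{-c'n}$, we have $\|u\|\le2$, and the projection of $u$ onto a given subspace of dimension $\lceil cn\rceil$ has squared norm at least $c/2$. Apply this to the leading left and right singular subspaces of $J_{0,k}$, and take a union bound over $k\le e^{\min(c,c'/2)n}$. ∎

Thus, on subexponential horizons, finite width does not change the rate at which gradients explode.

## 5 Discussion and Future Work

Theorem 2.1 concerns typical orbits for an exponentially long time. Theorem 2.3 concerns infinite time, but its orbits may form a null set. We do not prove that Lebesgue-typical orbits remain chaotic forever, and we cannot exclude stable cycles that are reached only after an exponential transient.

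Our constants are not sharp. We control a small positive fraction of the Lyapunov spectrum, whereas [9, 10] predict all of it. Continuous time, external inputs and non-Gaussian weights also remain open.

## 6 Gaussian Estimates

### 6.1 Mean-Field Maps and a Contraction Estimate

**Lemma 6.1.** *The map $\mathcal Q$ has a unique positive fixed point $q$. It attracts $(0,1]$, and $0<\mathcal Q'(q)<1$. Moreover $0<a<1<e^\lambda$.*

*Let $\psi(s)=\mathbb E\,\sigma(\zeta)\sigma(\zeta')$ for centered Gaussians with variances $q$ and covariance $s$. Then $\psi$ is odd, and $\psi(s)/s$ increases strictly from $a^2$ to $1$ on $(0,q]$.*

*Proof.* For $\zeta\sim\mathcal N(0,s)$, concavity and boundedness give $0<s\mathcal Q'(s)=\mathbb E\,\zeta\sigma'(\zeta)\sigma(\zeta)<\mathcal Q(s)$. So $\mathcal Q$ increases, while $\mathcal Q(s)/s$ decreases strictly from $g^2$ to $0$. This proves the claims about $\mathcal Q$.

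Expand $\sigma(\sqrt q\,z)=\sqrt q\sum_{k\text{ odd}}b_kH_k(z)$ in orthonormal Hermite polynomials. Then
$$\sum b_k^2=1,\qquad a=b_1,\qquad e^{2\lambda}=\sum kb_k^2,\qquad \psi(s)=q\sum b_k^2(s/q)^k.$$
Since $\sigma$ is not linear, the remaining claims follow. ∎

**Lemma 6.2.** *There are $\gamma\in(0,1)$ and $\beta_0>0$ such that the following holds with probability at least $1-e^{-cn}$. We have $\|W\|_{\rm op}\le3$, and*
$$\|(a+S_k)W\cdots(a+S_1)W\|_{\rm op}\le C\gamma^k$$
*for all $k$ and all vectors $S_j$ with $\|S_j\|_\infty\le2g$ and $\|S_j\|\le\beta_0$.*

*Proof.* Fix $k$ with $a^k(k+2)+2gk(k+2)^2a^{k-1}\le1/4$. By submultiplicativity it suffices to bound products of this length by $1/2$.

The event $\|W\|_{\rm op}\le3$ has probability $1-e^{-cn}$. On it, $\|W^j\|_{\rm op}$ and $\langle u,W^jv\rangle$, for unit $u,v$ and $1\le j\le k$, are Lipschitz functions of $W$ in the Frobenius norm. We apply Gaussian concentration to Lipschitz extensions of these functions.

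Bai and Yin [20] proved that $\limsup_n\|W^j\|_{\rm op}\le j+1$ almost surely. Hence $\|W^j\|_{\rm op}\le j+2$ with probability $1-e^{-cn}$. In the expanded product, the terms with at most one factor $S$ therefore contribute at most $1/4$.

Every other term contains a factor $SW^jS'$ with $j\ge1$. By orthogonal invariance, $\mathbb E\langle u,W^jv\rangle=n^{-1}\mathbb E\operatorname{tr}W^j\,\langle u,v\rangle=o(1)$. Unit vectors with at most $\beta_0n$ nonzero coordinates admit support-preserving $1/4$-nets of total size $\exp(C\beta_0\log(1/\beta_0)n)$. A union bound shows that all submatrices of $W^j$ with at most $\beta_0n$ rows and columns have arbitrarily small norm, if $\beta_0$ is small. Finally, $|S|\le\sqrt{\beta_0}$ outside a set of $\beta_0n$ coordinates. So the remaining terms contribute at most $1/4$ for small $\beta_0$. ∎

From now on we work on this event.

Write $D(x)=\sigma'(Wx)$, and call any vector in $[0,g]^n$ a *gain*. For all $x,y$ we have $F(y)-F(x)=\tilde DW(y-x)$ for a *secant gain* $\tilde D$, with $|\tilde D-D(x)|\le C|W(y-x)|$ coordinatewise.

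Given $x,w\in\mathbb R^n$, let $(\zeta,\zeta')$ be centered Gaussian with covariance equal to the Gram matrix of $(x,w)$. Let $\mathcal W(x,w)$ be the 2-Wasserstein distance between its law and the empirical law of the pairs $((Wx)_i,(Ww)_i)$. This distance is 4-Lipschitz in each argument.

Suppose $\|x\|,\|w\|\le1$. For a gain $\tilde D$, put $w^+=\tilde DWw$ and $e=\mathcal W(x,w)+\|\tilde D-D(x)\|$. An optimal coupling, Hölder's inequality and Gaussian integration by parts give

$$\langle F(x),F(w)\rangle=\mathbb E\,\sigma(\zeta)\sigma(\zeta')+O(\mathcal W(x,w)),\tag{6.1}$$

$$\langle F(x),w^+\rangle=\mathcal Q'(\|x\|^2)\langle x,w\rangle+O(e),\qquad \|w^+\|=\big(\mathbb E\,\sigma'(\zeta)^2\zeta'^2\big)^{1/2}+O(\sqrt e),\tag{6.2}$$

$$\|S\,Ww\|\le\|S\|_\infty\mathcal W(0,w)+2(\|S\|_\infty\|S\|)^{1/2}\quad\text{for every vector }S.\tag{6.3}$$

The expectation in (6.1) is a $C^1$ function of the covariance matrix.

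### 6.2 Regular Subspaces

An *array* $X=(x_i)_{i\le K}$ is a list of vectors, called its columns. Maps act on arrays column by column, and a bar denotes an average over column indices. Put $\Sigma_X=\frac1K\sum_i\langle x_i,\cdot\rangle x_i$ and $\|X\|^2=\operatorname{tr}\Sigma_X$. Define

$$\|X\|_{(N)}=\max_{\operatorname{rank}\Pi\le N}\|\Pi X\|,\qquad \mu(X)=\max_{i,j}\big|\langle x_i,x_j\rangle-q\mathbf 1_{i=j}\big|,$$

where $\Pi$ ranges over orthogonal projections. Thus $\|X\|_{(N)}^2$ is the sum of the $N$ largest eigenvalues of $\Sigma_X$. This defines a norm, and

$$\|AX\|_{(N)}\le\|A\|_{\rm op}\|X\|_{(N)},\qquad\|X\|_{(LN)}\le\sqrt L\,\|X\|_{(N)},\qquad\|X\|_{(N)}^4\le N\,\overline{\langle x_i,x_j\rangle^2}.\tag{6.4}$$

If the range of $\Pi$ contains the $N$ leading eigenvectors, then $\|\Sigma_{\Pi^\perp X}\|_{\rm op}\le\|X\|_{(N)}^2/N$. Let $\mathcal W(X,X')$ be the root mean square of $\mathcal W(x_i,x_i')$. Let $\chi_R$ denote truncation to $[-R,R]$.

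Fix integers $B,\Lambda\ge1$. A subspace is *regular* if the following hold for all arrays $X,X'$ with $K\le\Lambda B$ columns in its unit ball, and all integers $1\le L,R\le\Lambda$:

$$\mathcal W(X,X')\le C\big(\|X\|_{(B)}+\|X'\|_{(B)}+1/\Lambda\big),\tag{R1}$$

$$\|r(WX)\|_{(LB)}\le CL^{1/4}\big(\|X\|_{(B)}+\mu(X)^2+(B/K)^{1/4}\big),\tag{R2}$$

$$\|r'(WX)\,\chi_R(WX')\|_{(LB)}\le C/R+CR^5L^{1/2}\big(\|X\|_{(B)}+\mu(X)\big).\tag{R3}$$

An *algorithm* is a deterministic measurable procedure that accesses $W$ only through adaptive queries $x\mapsto Wx$. Its *span* is the span of the queried vectors. An algorithm with *advice* $b$ means a fixed list of at most $e^b$ algorithms, one of which we select after seeing $W$.

**Proposition 6.3.**

*(a) For each $\Lambda$ there is $\kappa>0$ with the following property. Let $B\le\kappa n$, and fix at most $e^{Bn}$ algorithms with at most $\kappa n$ queries each. Outside an event of probability $e^{-Bn}$, all their spans are regular.*

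*(b) Fix $b\in(0,1)$, a deterministic $u$ with $\|u\|\le1$, and at most $e^{bn}$ algorithms whose number of queries is bounded independently of $n$. Outside an event of probability $e^{-cn}$, all $x,w$ in the unit ball of any one span satisfy $\mathcal W(x,w)\le C\sqrt b$ and $|\langle u,F(w)\rangle|\le C\sqrt b$.*

*Proof.* Orthonormalize the queries of one algorithm, adding queries if necessary, to obtain $e_1,\dots,e_N$ with $N=\lfloor\kappa n\rfloor$. Each $e_j$ is determined by $We_1,\dots,We_{j-1}$. Hence $\Gamma=(We_1,\dots,We_N)$ has independent standard Gaussian entries. Identify the span with $\mathbb R^N$. Then $WX=\Gamma X$, and regularity is a property of $\Gamma$.

Both sides of (R1)–(R3) are Lipschitz in the columns, with constants depending on $\Lambda$. It therefore suffices to treat columns in a net whose mesh depends only on $\Lambda$. The resulting error is absorbed by the terms $1/\Lambda$, $(B/K)^{1/4}$ and $1/R$. For small $\kappa$, there are at most $e^{Bn}$ choices of $(X,X',L,R)$. So it suffices to prove each inequality for deterministic arrays, with failure probability $e^{-4Bn}$.

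We use the following form of Gaussian concentration.

$(*)$ If $\|\Sigma_X\|_{\rm op},\|\Sigma_{X'}\|_{\rm op}\le v$, then an $A$-Lipschitz function of the arrays $(\Gamma X,\Gamma X')$ exceeds its mean by more than $CA\sqrt{vB}$ with probability at most $e^{-4Bn}$.

Indeed, such a function is $A\sqrt{2v/n}$-Lipschitz in $\Gamma$.

*Proof of (R1).* Remove from each array its projection onto its $B$ leading eigenvectors. This changes $\mathcal W$ by at most $4(\|X\|_{(B)}+\|X'\|_{(B)})$. For the remaining arrays, the mean of $\mathcal W$ tends to zero uniformly, by the Wasserstein law of large numbers in $\mathbb R^2$. Now apply $(*)$.

*Proof of (R2).* Put $\alpha=\|X\|_{(B)}$ and $\mu=\mu(X)$. Let $\Pi$ project onto the $B$ leading eigenvectors. Replacing $X$ by $\Pi^\perp X$ costs $C\alpha$, and $(*)$ costs another $C\alpha$. It remains to bound the mean.

Write $p_i=\|\Pi x_i\|$ and $c_{ij}=\langle\Pi^\perp x_i,\Pi^\perp x_j\rangle$. Then
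$$\overline{p_i^2}=\alpha^2,\qquad \frac1K\sum_jc_{ij}^2\le\frac{\alpha^2}B\ \text{ for each }i,\qquad |c_{ij}-q\mathbf 1_{i=j}|\le\mu+p_ip_j .$$

Let $(\zeta_i)$ be Gaussian with covariance $(c_{ij})$. At fixed variances, the $k$-th derivative of $\mathbb E\,r(\zeta_i)r(\zeta_j)$ with respect to the covariance is $\mathbb E\,r^{(k)}(\zeta_i)r^{(k)}(\zeta_j)$. The functions $r$ and $r''$ are odd. By the definition of $a$, $|\mathbb E\,r'(\zeta_i)|\le C|c_{ii}-q|$. Taylor's formula therefore gives, for $i\ne j$,
$$\big(\mathbb E\,r(\zeta_i)r(\zeta_j)\big)^2\le Cc_{ij}^2\big(|c_{ii}-q||c_{jj}-q|+c_{ij}^2\big)^2\le Cc_{ij}^2(\mu^4+p_i^2+p_j^2).$$

The rows of $\Gamma$ are independent and $K\le n$. Hence (6.4) yields
$$\mathbb E\|r(\Gamma\Pi^\perp X)\|_{(LB)}^4\le CLB\big(\alpha^2(\mu^4+\alpha^2)/B+1/K\big).$$
Since $\mu\sqrt\alpha\le\mu^2+\alpha$, this proves (R2).

*Proof of (R3).* Put $B'=LR^8B$, which is at most $n$ for small $\kappa$. Let $\Pi$ project onto the span of the $B'$ leading eigenvectors of both arrays. By (6.4), $\|\Pi X\|\le CR^4L^{1/2}\|X\|_{(B)}$, so we may replace $X$ by $\Pi^\perp X$.

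Condition on $\Gamma\Pi$. Each entry of the array now has the form $r'(\zeta)\chi_R(h+\zeta')$. Here $h$ is an entry of $\Gamma\Pi X'$, and $\|\Gamma\Pi X'\|\le3$. Since $r'$ is even, $\mathbb E\,r'(\zeta)\zeta'=0$. Also
$$|\chi_R(h+\zeta')-\chi_R(h)-\zeta'|\le|\zeta'|(|h|+|\zeta'|)/R .$$
The conditional mean of an entry in column $i$ is therefore at most $CR(\mu(X)+\|\Pi x_i\|^2)+C(1+|h|)/R$ in absolute value. The array of means thus obeys (R3).

The centered array has independent rows, whose entries are bounded by $CR$ and are $CR$-Lipschitz in $(\zeta,\zeta')$. By Gaussian interpolation, the covariance of two entries of a row is at most $CR^2$ times the sum of the absolute cross-covariances of their arguments. These cross-covariances have mean square at most $1/B'$ over pairs of columns. By (6.4), the expected $(LB)$-norm of the centered array is at most $CR(LB/B'+LB/n)^{1/4}\le C/R$. Its deviation is at most $CR\sqrt{B/B'}$ by $(*)$. This proves (a).

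For (b), the dimension of each span is bounded, so a net of mesh $\sqrt b$ has bounded size. For fixed $x,w$, both quantities are $C/\sqrt n$-Lipschitz in $\Gamma$. Their means are $o(1)$, because $\sigma$ is odd. Concentration and a union bound finish the proof. ∎

### 6.3 From Small Overlaps to Spread Arrays

**Lemma 6.4.** *Fix $\mu\in(0,1/2)$ and $\Lambda$, and let $B$ be large. Let $I$ be a finite set with $|I|\ge e^{B/300}$. For $1\le s\le k$, let $(y_s(i))_{i\in I}$ be vectors in the unit ball whose pairwise inner products are at most $\mu$ in absolute value. For each $K\le\Lambda B$, one can choose $K$ distinct indices so that all $k$ resulting arrays satisfy*
$$\|X_s\|_{(B)}^2\le C\mu\sqrt{\log(1/\mu)}+\sqrt{2kB/K}.$$

*Proof.* Fix $s$, and let $y,y'$ be independent uniform samples from the $s$-th family. Let $p$ be the largest even integer not exceeding $B/(300\log(1/\mu))$. Then $\|\mathbb E\,y^{\otimes p}\|^2=\mathbb E\langle y,y'\rangle^p\le2\mu^p$.

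Let $\Pi$ have rank $B$, and let $u$ be uniform on the unit sphere of its range. Put
$$m_p=\|\mathbb E\,u^{\otimes p}\|^2=\frac{(p-1)!!}{B(B+2)\cdots(B+p-2)}\ge\Big(\frac p{2eB}\Big)^{p/2}.$$
We have $\langle\mathbb E\,y^{\otimes p},\mathbb E\,u^{\otimes p}\rangle=m_p\,\mathbb E\|\Pi y\|^p$. By Cauchy–Schwarz, $(\mathbb E\|\Pi y\|^p)^2\le2\mu^p/m_p$. Jensen's inequality gives $\mathbb E\|\Pi y\|^2\le C\mu\sqrt{\log(1/\mu)}$.

Now sample $K$ indices independently. With probability at least $1/2$, every $\Sigma_{X_s}$ is within $\sqrt{2k/K}$ of its mean in the Hilbert–Schmidt norm. The indices are distinct with probability greater than $1/2$. Since $\Pi$ has Hilbert–Schmidt norm $\sqrt B$, the claim follows. ∎

## 7 Proofs of the Spreading Estimates

In this section, $C_m$ may also depend on $m$. Recall that gains satisfy $\|\tilde DW\|_{\rm op}\le3g$.

### 7.1 Tangent Arrays

**Lemma 7.1.** *Given $m,L\ge1$ and $\varepsilon'>0$, there are $R$ and $\beta>0$ such that the following holds for $\Lambda\ge1/\beta$. Let $X_0,\dots,X_m,U_0$ have $K\le\Lambda B$ columns in the unit ball, with $\|X_j\|_{(B)},\mu(X_j)\le\beta$. Let $U_{j+1}=\tilde D_jWU_j$, where each column of $\tilde D_j$ is a gain within $\beta$ of the corresponding column of $D(X_j)$. Define*
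$$P_0=0,\qquad P_{j+1}=aWP_j+r'(WX_j)\,\chi_{AR}(WU_j),\qquad A=(3g)^m.$$
*If all $X_j,U_j,P_j$ lie in one regular subspace, then $\|U_j\|_{(LB)}\le C\gamma^j+\varepsilon'$ for $j\le m$.*

*Proof.* The columns of $U_j$ have norm at most $A$. Those of $P_j$ have norm at most $C_m$, whatever $R$ is. By (R3),
$$\|P_j\|_{(LB)}\le C_m(1/R+R^5L^{1/2}\beta).$$

The difference $V_j=U_j-P_j$ satisfies
$$V_{j+1}=(a+S_j)WV_j+S_jWP_j,\qquad S_j=\tilde D_j-D(X_j)+r'(WX_j)\Big(1-\frac{\chi_{AR}(WU_j)}{WU_j}\Big),$$
where $0/0=1$. The last bracket lies in $[0,1]$. In each column it vanishes outside a fraction $9/R^2$ of the coordinates. So each column of $S_j$ has supremum norm at most $2g$ and norm at most $\beta+3g/R$.

By (6.3) and (R1),
$$\|S_jWP_j\|\le C_m\big(\|P_j\|_{(B)}+(\beta+1/R)^{1/2}\big).$$
Choose $R$ large and then $\beta$ small. Lemma 6.2, applied to each column, gives $\|V_j\|\le C\gamma^j+\varepsilon'/2$. Also $\|P_j\|_{(LB)}\le\varepsilon'/2$. ∎

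Call a sequence $w_0,\dots,w_{m+1}$ *$\varepsilon$-anomalous* if
$$\big|\|w_{m+1}\|-e^\lambda\|w_m\|\big|>\varepsilon\max_{j\le m}\|w_j\| .$$

**Lemma 7.2.** *For each $\varepsilon>0$ there are $m$ and $\beta>0$ with the following properties. Consider sequences $x_{j+1}=F(x_j)$ and $w_{j+1}=\tilde D_jWw_j$, for $0\le j\le m$, such that*
$$\|x_j\|\le1,\qquad\big|\|x_j\|^2-q\big|\le\beta,\qquad\|\tilde D_j-D(x_j)\|\le\beta,\qquad\max_{j\le m}\|w_j\|=1 .$$

*(a) If $\mathcal W(x_j,w_j)\le\beta$ for all $j\le m$, then $w$ is not $\varepsilon/4$-anomalous.*

*(b) Let $K\le\Lambda B$ such sequences form arrays $X_j,U_j$ with $\|X_j\|_{(B)},\mu(X_j)\le\beta$, where $\Lambda\ge1/\beta$. If these arrays and the $P_j$ of Lemma 7.1 lie in a regular subspace, then some column is not $\varepsilon/4$-anomalous.*

*Proof.* Suppose that $\beta\le\beta_1$ and that $\mathcal W(x_j,w_j)\le\beta_1$ for $m/2\le j\le m$. Since $\mathcal Q'(q)<1$, the first formula in (6.2) gives $|\langle x_m,w_m\rangle|\le Ce^{-m/C}+C\beta_1$ for small $\beta_1$.

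The main term in the second formula of (6.2) is continuous in the Gram matrix. It equals $e^\lambda\|w\|$ when $\|x\|^2=q$ and $\langle x,w\rangle=0$. So we can fix $\beta_1$ such that $w$ is not $\varepsilon/4$-anomalous, for every large $m$. This proves (a).

In (b), Lemma 7.1 with $L=1$ and (R1) give $\mathcal W(X_j,U_j)\le C(\gamma^j+\varepsilon'+\beta)$. Hence some column satisfies
$$\mathcal W(x_j,w_j)\le C\sqrt{m+1}\,(\gamma^{m/2}+\varepsilon'+\beta)\quad\text{for all }m/2\le j\le m.$$
Choose $m$, then $\varepsilon'$, then $\beta$, so that this is at most $\beta_1$. ∎

### 7.2 Orbit Arrays

**Lemma 7.3.** *There are integers $m_0,L$ and constants $\alpha_0,c_0>0$, depending only on $\sigma$, with the following property. Let $X_j=F^j(X_0)$ and $X_j'=F^j(X_0')$ have $K\le\Lambda B$ columns in the unit ball, with $\mu(X_j),\mu(X_j')\le\mu$ for $j\le m_0$. Suppose that*
$$\|X_0\|_{(LB)},\ \|X_0'\|_{(LB)}\le\alpha\le\alpha_0,\qquad\mu^2+(B/K)^{1/4}\le c_0\alpha .$$
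*An algorithm that knows $X_0,X_0',\alpha$ can make $CK$ queries and discard at most half of the column indices, so that the following holds. If its span is regular, the remaining arrays satisfy $\|X_{m_0}\|_{(LB)},\|X'_{m_0}\|_{(LB)}\le\alpha/2$.*

*Proof.* Write $m=m_0$. Let $\Pi$ project onto the $LB$ leading eigenvectors of $\Sigma_{X_0}$. Discard the indices with $\|\Pi x_i\|>2\alpha$, and do the same for $X_0'$. Each operation removes at most a quarter of the indices. We treat $X$; the argument for $X'$ is identical.

On the remaining columns put $Q_j=F^j(\Pi^\perp X_0)$. Then
$$\|Q_0\|_{(LB)}\le\sqrt2\,\alpha,\qquad\|Q_0\|_{(B)}\le\sqrt2\,\alpha L^{-1/2}.$$
Each column of $X_j-Q_j$ has norm at most $C_m\alpha$, so $\mu(Q_j)\le\mu+C_m\alpha$.

Set $\nu=\mu^2+\alpha^2+(B/K)^{1/4}\le(c_0+\alpha_0)\alpha$. We have $Q_{j+1}=aWQ_j+r(WQ_j)$. Applying (R2) with $L=1$ repeatedly gives $\|Q_j\|_{(B)}\le C_m(\alpha L^{-1/2}+\nu)$. Then (R2) with general $L$, together with Lemma 6.2, gives
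$$\|Q_m\|_{(LB)}\le C\gamma^m\alpha+C_mL^{-1/4}\alpha+C_mL^{1/4}\nu .$$

The arrays $U_j=(X_j-Q_j)/(2\alpha)$ evolve by secant gains within $C_m\alpha$ of $D(Q_j)$. The algorithm queries $X_j$, $Q_j$ and the associated $P_j$. If $c_0$ and $\alpha_0$ are small in terms of $m$ and $L$, then Lemma 7.1 applies along $Q_j$ with $\varepsilon'=1/20$. Here $\Lambda\ge K/B$ is automatically large enough. Therefore
$$\|X_m\|_{(LB)}\le\big(C\gamma^m+C_mL^{-1/4}+C_mL^{1/4}(c_0+\alpha_0)+1/10\big)\alpha .$$
Choose $m$, then $L$, then $c_0$ and $\alpha_0$. ∎

## 8 Geometry of Good Sets

### 8.1 Parameters and One-Step Conditions

Fix $0<\varepsilon\le\min(1,\lambda/1000)$. We choose constants in the following order. Each is sufficiently small or large in terms of the earlier ones.

1. $m$ and $\beta$ are given by Lemma 7.2.
2. $\Lambda_1$ is an integer with $\sqrt{2(m+1)/\Lambda_1}\le\beta^2/2$.
3. $\delta$ is small, $\ell$ is large, $\omega$ is small and $\eta$ is small, in this order.
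4. $\Lambda$ is large, and $t_*\ge\ell+m$ is such that $|q_s-q|\le\eta$ for $s\ge t_*-\ell-m$.
5. $T$ is a large multiple of $100$.

From now on $M$ denotes constants, changing from line to line, that may depend on all these choices except $T$. Put

$$d=\lfloor n/T^3\rfloor,\qquad B=\lceil10\lambda Td\rceil,\qquad\theta=e^{-0.8\lambda T},\qquad\theta'=e^{-0.75\lambda T}.$$

Fix $z\in[-1,1]^{n-d}$. For $\xi\in\mathbb R^d$ let $x_t(\xi)=F^t(\xi,z)$ and $Y_t(\xi)=D_\xi x_t(\xi)$. Let $\Xi=\{|\xi|\le\sqrt d\}$, which contains $[-1,1]^d$. We assume that $|\|x_0(\xi)\|^2-1/3|\le\eta$ on $\Xi$. This holds for all but an $e^{-cn}$ fraction of the vectors $z$.

For two points $\xi,\xi'$, write
$$\Delta_s=x_s(\xi')-x_s(\xi),\qquad\rho_t(\xi,\xi')=\max_{0\le s\le t}e^{\lambda(t-s)/2}\|\Delta_s\| .$$
The $\rho_t$ are metrics, and they increase with $t$. Two points are *neighbors at time $t$* if $t<2T$ or $\rho_{t-T}(\xi,\xi')\le\theta$. They are then also neighbors at all earlier times.

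A gain is *admissible* for $\xi$ at time $s$ if it is within $\sqrt\omega$ of $D(x_s(\xi))$. Secant gains between points within $2\omega$ of $x_s(\xi)$ are admissible.

We consider four conditions on an ordered pair $(\xi,\xi')$ at time $t$.

- **(P1)** $\mathcal W(x_{t-j}(\xi),x_t(\xi'))\le\eta$ for $0\le j\le\min(t,T/100)$.
- **(P2)** $\|Y_{t+1}(\xi)v\|\ge e^{\lambda-\varepsilon}\|Y_t(\xi)v\|$ for all $v\in\mathbb R^d$.
- **(P3)** $\|\tilde D_tW\cdots\tilde D_{t-\ell+1}W\|_{\rm op}\le e^{(\lambda+\varepsilon)\ell}$ for all gains admissible for $\xi$.
- **(P4)** If $e^{-\lambda T/4}\le\|\Delta_t\|\le\omega$ and $\|\Delta_t\|=\max_{t-m\le s\le t}\|\Delta_s\|$, then $\|\Delta_{t+1}\|\ge e^{\lambda-\varepsilon}\|\Delta_t\|$.

For $t<t_*$, the factor in (P2) is replaced by a small positive constant depending only on $\sigma$. Conditions (P3) and (P4) are imposed only for $t\ge t_*+m$.

A set $\mathcal G\subset\Xi$ is *good up to time $t$* if, for every $s<t$, all pairs in $\mathcal G$ that are neighbors at time $s$ satisfy these conditions at time $s$. This includes the pairs $(\xi,\xi)$.

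Let $\xi$ lie in such a set, and let $s\le u\le t$. From (P1), (6.1) and Lemma 6.1,
$$\big|\|x_s\|^2-q_s\big|\le C\eta.\tag{8.1}$$
From (P2) and (P3), for admissible gains,
$$\|\tilde D_{u-1}W\cdots\tilde D_sW\|_{\rm op}\le Me^{(\lambda+\varepsilon)(u-s)},\qquad\|Y_uv\|\ge M^{-1}e^{(\lambda-\varepsilon)(u-s)}\|Y_sv\|.\tag{8.2}$$
Applying the first bound to secant gains, inductively in $u$, gives
$$\|F^{u-s}(y)-x_u\|\le Me^{(\lambda+\varepsilon)(u-s)}\|y-x_s\|\quad\text{whenever the right side is at most }\omega.\tag{8.3}$$
Telescoping and using both bounds in (8.2) gives
$$\|\tilde D_{u-1}W\cdots\tilde D_sW\,Y_sv-Y_uv\|\le M\|Y_uv\|\sum_{s\le j<u}e^{2\varepsilon(u-j)}\|\tilde D_j-D(x_j)\|_\infty.\tag{8.4}$$

We also need a covering bound. For $b\le1$,

$$\text{a ball of radius }bh\text{ in }(\mathbb R^n,\|\cdot\|)\text{ is covered by }e^{Cbn}\text{ cubes of side }h.\tag{8.5}$$

Indeed, if $\|y\|\le bh$, then rounding $y/h$ gives an integer vector of $\ell^1$-norm at most $k=\lfloor4b^2n\rfloor$. There are at most $\binom{2n+k}k\le e^{Cbn}$ such vectors.

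### 8.2 Flat Cells

**Lemma 8.1.** *Let $\xi$ lie in a set that is good up to time $s$, and let $h\le\theta e^{\lambda T/100}$. For at least half, by volume, of the vectors $v$ with $\|Y_s(\xi)v\|\le h$,*
$$\|x_u(\xi+v)-x_u(\xi)-Y_u(\xi)v\|\le\tfrac\theta{10}e^{-\lambda(s-u)}\qquad\text{for all }u\le s.$$

*Proof.* Take $v$ uniform in this ellipsoid. By (8.2), each coordinate of $WY_uv$ is a linear functional of $v$ bounded by $M\sqrt n\,he^{-(\lambda-\varepsilon)(s-u)}$. A linear functional bounded by $b$ on a centered $d$-dimensional ellipsoid has fourth moment at most $3b^4/d^2$. Hence
$$\mathbb E\|(WY_uv)^2\|\le MT^3h^2e^{-2(\lambda-\varepsilon)(s-u)}.$$
By Markov's inequality, with probability at least $1/2$ we have $\|(WY_uv)^2\|\le MT^3h^2e^{-1.5\lambda(s-u)}$ for all $u\le s$.

The error vector $E_u$ in the statement satisfies $E_0=0$ and
$$E_{u+1}=\tilde D_uWE_u+O\big(\|(WY_uv)^2\|\big),$$
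where $\tilde D_u$ is the secant gain between $x_u+Y_uv$ and $x_u+Y_uv+E_u$. By induction these gains are admissible, and (8.2) gives $\|E_u\|\le MT^3h^2e^{-1.5\lambda(s-u)}$. Finally, $MT^3h^2\le\theta/10$. ∎

For the rest of this section, fix $t\ge2T$ and a set $\mathcal G$ that is good up to time $t$. Put $t_0=t-T$.

**Lemma 8.2.** *The set $\mathcal G$ can be partitioned into finitely many cells, each with a base point $\xi_*$ and a matrix $Y=Y_{t_0}(\xi_*)$, with the following properties.*

*(a) For $\xi,\xi'$ in one cell, we have $\rho_{t_0}(\xi,\xi')\le\theta$, and $\rho_{t_0}(\xi,\xi')$ is within a factor $M$ of $\|Y(\xi'-\xi)\|$. Moreover, for all $v$,*
$$\|\Delta_{t_0}-Y(\xi'-\xi)\|\le M\theta'\|Y(\xi'-\xi)\|,\qquad\|Y_{t_0}(\xi)v-Yv\|\le M\theta'\|Yv\|.$$

*(b) Every $\rho_{t_0}$-ball of radius $2\theta$ meets at most $M^d$ cells.*

*(c) The sum over all cells of $\operatorname{vol}\{v:\|Yv\|\le\theta\}$ is at most $M^d$.*

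*Proof.* Consider a subset of $\mathcal G$ of $\rho_{t_0}$-diameter at most $5\theta$. Apply (8.5) to $Wx_s$ for each $s\le t_0$. This splits the subset into at most $\exp(Cne^{-0.05\lambda T})\le e^d$ parts, on each of which
$$\|W\Delta_s\|_\infty\le\theta'e^{-\lambda(t_0-s)/4}\qquad(s\le t_0).$$
On one part, apply (8.4) from time $0$, first to the secant gains and then to the gains $D(x_j(\xi'))$. The sum in (8.4) is at most $M\theta'$. Together with (8.2), this gives all the comparisons in (a).

Choose a maximal set $\mathcal N\subset\mathcal G$ with pairwise $\rho_{t_0}$-distances greater than $\theta/2$. Assign each point of $\mathcal G$ to a point of $\mathcal N$ within $\theta/2$, and split each class as above. The resulting parts are the cells, and (a) holds.

For (b), the relevant points of $\mathcal N$ form a set of diameter at most $5\theta$. Split it into $e^d$ parts. On each part $\rho_{t_0}$ is comparable to a norm on $\mathbb R^d$, so each part has at most $M^d$ points.

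For (c), let $\xi,\xi'\in\mathcal G$ satisfy $\rho_{t_0}(\xi,\xi')\le\theta$. Repeat the telescoping in (8.4) with the Hilbert–Schmidt norm of the diagonal factor, which is $\sqrt n\,\|D(x_j(\xi'))-D(x_j(\xi))\|$. It shows that the map $Y_{t_0}(\xi)v\mapsto Y_{t_0}(\xi')v$ differs from the inclusion by at most $M\theta\sqrt n\le\sqrt d$ in the Hilbert–Schmidt norm. Its volume factor is thus at most $2^d$. By symmetry, the ellipsoids at $\xi$ and $\xi'$ have the same volume up to a factor $2^d$.

By Lemma 8.1 with $h=\theta/M$ and (8.2), the $\rho_{t_0}$-ball of radius $\theta/4$ around $\xi\in\mathcal N$ has volume at least $M^{-d}\operatorname{vol}\{v:\|Y_{t_0}(\xi)v\|\le\theta\}$. These balls are disjoint. They lie in $\{|\xi|\le2\sqrt d\}$, which has volume at most $C^d$. This proves (c). ∎

### 8.3 Separated Points and Thin Sets

Two points of a cell are *separated* if $\|\Delta_s\|\ge e^{-\lambda T/4}$ for some $s\in[t_0,t_0+0.7T]$. A *cluster* is the set of points of a cell that are not separated from a given point of that cell. A subset of $\mathcal G$ is *thin* if its intersection with each cell is covered by at most $e^{0.06\lambda Td}$ clusters.

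**Lemma 8.3.**

*(a) Separated points satisfy $|\langle x_s(\xi),x_s(\xi')\rangle|\le C\eta$ for $t-0.03T\le s\le t$.*

*(b) A thin set has outer volume at most $e^{-d}$. Its intersection with any $\rho_{t_0}$-ball of radius $\theta$ is covered by $e^{0.93\lambda Td}$ sets of $\rho_t$-diameter at most $\theta$.*

*Proof.* (a) The two points are neighbors at all times up to $t$, and $\|\Delta_s\|\le\theta$ for $s\le t_0$. From the first time that $\|\Delta_s\|\ge e^{-\lambda T/4}$, condition (P4) applies repeatedly. Within $0.26T$ further steps the distance enters $(\omega,3g\omega]$. By (8.1), the inner product is then in $[0,q-\omega^2/3]$.

By (P1) and (6.1), the inner product evolves as $y\mapsto\psi(y)+O(\eta)$. Since $\eta$ is small in terms of $\omega$, Lemma 6.1 shows that it falls below $C\eta$ in absolute value within $M\le0.01T$ steps, and stays there.

(b) By (8.5), a cluster splits into at most $\exp(CTne^{-\lambda T/8})\le e^d$ parts on which $\|W\Delta_s\|_\infty\le e^{-\lambda T/8}$ for $t_0\le s\le u:=t_0+0.7T$. For two points of one part, Lemma 8.2(a), (8.2) and (8.4) give
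$$2e^{-\lambda T/4}\ge\|\Delta_u\|\ge\tfrac12\|Y_u(\xi)(\xi'-\xi)\|\ge M^{-1}e^{0.7(\lambda-\varepsilon)T}\|Y(\xi'-\xi)\|.$$
So each part has diameter at most $e^{-0.94\lambda T}=\theta e^{-0.14\lambda T}$ in the norm $\|Y\cdot\|$. By Lemma 8.2(c), a thin set has volume at most $M^de^{(0.06-0.14)\lambda Td}\le e^{-d}$.

By (8.3) and Lemma 8.2(a), a subset of a cell has $\rho_t$-diameter at most $\theta$ if its diameter in $\|Y\cdot\|$ is at most $M^{-1}\theta e^{-(\lambda+\varepsilon)T}$. Each part is covered by $M^de^{(0.86\lambda+\varepsilon)Td}$ such sets. Multiply by the numbers of parts, clusters and cells, using Lemma 8.2(b). ∎

## 9 Construction of the Good Sets

**Proposition 9.1.** *For each $z$ as above, the following holds with probability at least $1-e^{-cn}$. There are sets*
$$\Xi=\mathcal G_0=\dots=\mathcal G_{2T}\supset\mathcal G_{2T+1}\supset\cdots$$
*such that $\mathcal G_t$ is good up to time $t$ and, for $t\ge2T$, the set $\mathcal R_t=\mathcal G_t\setminus\mathcal G_{t+1}$ is thin in $\mathcal G_t$.*

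We work on the events of Proposition 6.3 for the lists of algorithms described below. These lists do not depend on $W$. The list used for $t\ge2T$ does not depend on $t$ either, so no union bound over time is needed.

### 9.1 Describing a Violation

Let $\mathcal G$ be good up to time $t$. Put $t_0=t-T$ if $t\ge2T$, and $t_0=0$ otherwise.

An algorithm *tracks* a pair $(\xi,\xi')$ in $\mathcal G$ if it has computed orbits $\hat x_s,\hat x_s'$ of $F$ that are within $e^{-\lambda T/2}$ of $x_s(\xi),x_s(\xi')$ for $t_0\le s\le t+1$. If (P2) fails at time $t$, we also require that it know $Y_{t_0}(\xi)v$ to relative accuracy $e^{-\lambda T/2}$, for some violating $v$.

**Lemma 9.2.** *Suppose that $t\ge t_*+m$ and that a tracked pair violates (P2), (P3) or (P4) at time $t$. With further advice $\delta n$ and $O(T)$ queries, the algorithm can compute an $\varepsilon/4$-anomalous sequence $\hat w_{u-m},\dots,\hat w_{u+1}$, for some $u\in(t-\ell,t]$. It satisfies $\hat w_{s+1}=\hat D_sW\hat w_s$, with gains such that $\|\hat D_s-D(\hat x_s)\|\le\beta$.*

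*Proof.* *Case (P4).* The sequence $\Delta_{t-m},\dots,\Delta_{t+1}$ is $\varepsilon/2$-anomalous, and $\|\Delta_t\|\ge e^{-\lambda T/4}$. Take $\hat w_s=\hat x_s'-\hat x_s$.

*Case (P2).* Since (P2) holds at earlier times, $\|Y_sv\|$ increases on $[t-m,t]$. So $Y_{t-m}v,\dots,Y_{t+1}v$ is $\varepsilon/2$-anomalous. By (8.5), advice $CTne^{-\lambda T/4}$ specifies gains $\hat D_s$ with
$$\|\hat D_s-D(x_s)\|_\infty\le e^{-\lambda T/4}\qquad(t_0\le s\le t).$$
Propagate the approximation of $Y_{t_0}v$ with these gains. By (8.2) and (8.4), the error is at most $MTe^{-\lambda T/4+4\varepsilon T}\|Y_tv\|$, which is negligible.

*Case (P3).* Divide the coordinates into $k=\lceil6/\delta\rceil$ blocks of size at most $\delta n/5$. Let $\mathcal C$ be the union of $1/2$-nets of the unit spheres of the blocks. Then $|\mathcal C|\le e^{\delta n/2}$, and every matrix $A$ satisfies $\|A\|_{\rm op}\le2\sqrt k\max_{w\in\mathcal C}\|Aw\|$.

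So some $w_{t-\ell+1}\in\mathcal C$, propagated by the violating gains $\tilde D_s$, has $\|w_{t+1}\|>e^{(\lambda+\varepsilon)\ell}/(2\sqrt k)$. We choose $\ell>m$ with $e^{\varepsilon\ell/2}>2\sqrt k(3g)^m$. Then some $u\in[t-\ell+1+m,t]$ satisfies
$$\|w_{u+1}\|>e^{\lambda+\varepsilon/2}\max_{s\le u}\|w_s\|,$$
since otherwise $\|w_{t+1}\|\le(3g)^me^{(\lambda+\varepsilon/2)\ell}$. Consequently $\|w_{u+1}\|-e^\lambda\|w_u\|>\frac\varepsilon2\max_{s\le u}\|w_s\|$, and this maximum is at least $1$.

The advice names $u$ and the element of $\mathcal C$. By (8.5), further advice $C\ell\omega^{1/4}n\le\delta n/4$ specifies each $\tilde D_s$ to accuracy $\omega^{1/4}$ in the supremum norm. The resulting error in $w_s$ is at most $C\ell(3g)^\ell\omega^{1/4}$, which is negligible. ∎

The algorithm can rescale this sequence to meet the normalization of Lemma 7.2.

### 9.2 The Initial Period

We show by induction on $t<2T$ that all pairs in $\Xi$ satisfy the conditions at time $t$.

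The map $F$ is $3g$-Lipschitz. Rounding $\xi$, $\xi'$ and a unit vector $v$ to accuracy $e^{-CT}$ therefore tracks the pair, with advice $CTd\le Cn/T^2$. Proposition 6.3(b) gives (P1), since $C/T\le\eta/2$.

Let $t<t_*+m$ and normalize $\|Y_0v\|=1$. Write $o_T(1)$ for quantities that tend to zero as $T\to\infty$, with all earlier constants fixed. Correct the gains as in Case (P2) above. The algorithm then computes $Y_sv$, for $s\le t$, with error $o_T(1)$ and total advice $Cn/T^2$. Thus $\mathcal W(x_s,Y_sv)=o_T(1)$.

Also $|\langle x_0,Y_0v\rangle|\le\sqrt{d/n}$. By (6.2), $\langle x_s,Y_sv\rangle=o_T(1)$, and
$$\|Y_{s+1}v\|=\big(\mathbb E\,\sigma'(\|x_s\|G)^2\big)^{1/2}\|Y_sv\|+o_T(1).$$
The factor on the right is bounded below by a positive constant. By (8.1), it is at least $e^{\lambda-\varepsilon/2}$ for $s\ge t_*$. This proves (P2) for $t<t_*+m$.

For $t\ge t_*+m$, a violation of (P2)–(P4) would let an algorithm with advice $2\delta n$ compute the sequence of Lemma 9.2. After rescaling, Proposition 6.3(b) gives $\mathcal W(\hat x_s,\hat w_s)\le C\sqrt\delta\le\beta$. This contradicts Lemma 7.2(a).

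### 9.3 The Inductive Step

Let $t\ge2T$, and partition $\mathcal G_t$ into cells.

**Claim.** *Fix two cells, possibly equal. Consider a family of pairs $(\xi_i,\xi_i')$, each violating one of (P1)–(P4) at time $t$. Suppose that the $\xi_i$ are pairwise separated points of the first cell, and the $\xi_i'$ are pairwise separated points of the second. Then the family has fewer than $e^{0.05\lambda Td}$ members.*

*Proof.* Suppose not. We first describe the pairs economically.

For each of the two cells, let $O$ be an isometry from $\mathbb R^d$ onto the range of $Y$. By Lemma 8.2(a), each point $\xi$ of the cell satisfies
$$\|x_{t_0}(\xi)-x_{t_0}(\xi_*)-Oy\|\le M\theta\theta'\quad\text{for some }|y|\le1.$$
Each unit vector in the range of $Y_{t_0}(\xi)$ is within $M\theta'$ of some $Oy$ with $|y|=1$.

Round $x_{t_0}(\xi_*)$, $O$ and the coefficient vectors $y$ to accuracy $e^{-2\lambda T}$, using the operator norm for $O$. By (8.3), the orbits of the rounded points stay within $Me^{(-0.55\lambda+\varepsilon)T}\le e^{-\lambda T/2}$ of the true ones until time $t+1$. Thus any $K\le\Lambda B$ of the pairs can be tracked with advice
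$$5\lambda Tdn+9\lambda TdK\le0.6\,Bn.\tag{9.1}$$
The two cells are paid for only once.

Sort the pairs by the violated condition, together with the lag $j$ in (P1) or the time $u$ in Lemma 9.2. There are at most $T$ types. So at least $e^{0.04\lambda Td}\ge e^{B/300}$ pairs have the same type, and we keep only those.

By Lemma 8.3(a) and (8.1), every array formed from the computed orbits $\hat x$ of distinct pairs has $\mu\le C\eta$ at all times in $[t-0.03T,t]$. The same holds for $\hat x'$. Lemma 6.4 therefore applies at these times.

*Violations of (P2)–(P4).* Use Lemma 6.4 to choose $K=\Lambda_1B$ pairs whose arrays $\hat X_s$ satisfy
$$\|\hat X_s\|_{(B)}^2\le C\eta\sqrt{\log(1/\eta)}+\beta^2/2\le\beta^2\qquad(u-m\le s\le u).$$
Compute their anomalous sequences by Lemma 9.2. This takes further advice $K\delta n\le0.1\,Bn$. Then query these sequences and the associated arrays $P_j$.

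The total advice is at most $Bn$. The number of queries is at most $MTK\le Mn/T\le\kappa n$, and $B\le\kappa n$. By Proposition 6.3(a), the span is regular. This contradicts Lemma 7.2(b).

*Violations of (P1).* Let $N=\lceil\log_2(\alpha_0\eta^{-3/2})\rceil$, with the constants of Lemma 7.3. Use Lemma 6.4 to choose $K=\Lambda B$ pairs such that
$$\|\hat X_{t-j-Nm_0}\|_{(LB)}\le\alpha_0,\qquad\|\hat X'_{t-Nm_0}\|_{(LB)}\le\alpha_0 .$$
This is possible by (6.4), since $\eta$ is small and $\Lambda$ is large. Both times lie in $[t-0.03T,t]$.

Run the procedure of Lemma 7.3 $N$ times, halving $\alpha$ each time. The advice and the number of queries obey the same bounds as before, so the span is regular. The hypotheses of the lemma hold at each stage, because $\alpha\ge\eta^{3/2}$ and
$$C\eta^2+(2^N/\Lambda)^{1/4}\le c_0\eta^{3/2}.$$
The remaining columns thus satisfy $\|\hat X_{t-j}\|_{(B)},\|\hat X_t'\|_{(B)}\le\eta^{3/2}$. By (R1),
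$$\mathcal W(\hat X_{t-j},\hat X_t')\le C(\eta^{3/2}+1/\Lambda)<\eta/2 .$$
But every column violates (P1), and so has $\mathcal W>\eta-8e^{-\lambda T/2}$. This is a contradiction. ∎

For each ordered pair of cells that contains a pair of neighbors at time $t$, choose a maximal family as in the Claim. Remove the clusters of all its points $\xi_i$ and $\xi_i'$. Let $\mathcal G_{t+1}$ be what remains.

By maximality, no violating pair of neighbors survives. Hence $\mathcal G_{t+1}$ is good up to time $t+1$. By Lemma 8.2(b), each cell occurs in at most $2M^d$ of these pairs of cells. It therefore loses at most $2M^de^{0.05\lambda Td}\le e^{0.06\lambda Td}$ clusters. This proves Proposition 9.1. ∎

## 10 Completion of the Main Theorems

### 10.1 Proof of Theorem 2.1

We may assume that $\varepsilon$ is as small as Section 8 requires. Write $x_0=(\xi,z)$ and condition on $z$. By Proposition 9.1 and Lemma 8.3(b), $\xi$ lies in $\mathcal G_t$ for all $t\le e^{d/4}+1$, except with probability $e^{-cn}$.

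Part 2 now follows from (8.2), since the range of $Y_t$ has dimension $d$. The statements about norms and empirical laws follow from (8.1) and (P1). It remains to bound the overlaps.

Let $t\ge2T$ and $s\le t-T$. On each cell of $\mathcal G_t$, the state $x_s$ is within $\theta$ of a fixed vector $y$ with $\|y\|\le1$. Suppose that $N$ pairwise separated points of the cell satisfy $|\langle x_s,x_t\rangle|>\varepsilon$. By Lemma 8.3(a), the Gram matrix of their states at time $t$ has norm at most $1+CN\eta$. Therefore
$$N\varepsilon^2/4\le\sum_{i\le N}\langle y,x_t(\xi_i)\rangle^2\le1+CN\eta,$$
and $N\le8/\varepsilon^2$. So the set of such points is thin, and has volume at most $e^{-d}$. A union bound covers all these pairs $s<t\le e^{d/4}$.

The remaining pairs have $t-s\le2T$. Apply Proposition 9.1 once more, with $200T$ in place of $T$. Then (P1) holds along the orbit for all lags $j\le2T$ and for exponentially many steps. Proposition 6.3(b), applied conditionally on $x_0$, gives $|\langle x_0,x_j\rangle|\le\eta$ for $1\le j\le2T$.

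By (6.1), the overlap $\langle x_s,x_{s+j}\rangle$ evolves by a Lipschitz map that fixes $0$, up to an error $O(\eta)$. After a number of steps that depends only on $\sigma$, both variances are close to $q$. The map is then a contraction near $0$, since $\psi'(0)=a^2<1$. Hence these overlaps remain below $C\eta\le\varepsilon$. ∎

### 10.2 Proof of Theorem 2.3

Fix $\varepsilon$ and one vector $z$ as in Section 8, and work on the event of Proposition 9.1. Put
$$T'=T/100,\qquad\tau_j=jT',\qquad N=\lceil e^{(\lambda-3\varepsilon)T'd}\rceil .$$
We build a tree whose nodes at level $j$ are closed $\rho_{\tau_j}$-balls of radius $\theta$. A node at level $j$ is *alive* if it is contained in $\mathcal G_{\tau_{j+1}}$. The root is centered at $0$. It lies in $\Xi$, so it is alive.

**Children.** Consider an alive node at level $j$ with center $\xi$. Apply Lemma 8.1 with $s=\tau_{j+1}$ and $h=\theta e^{(\lambda-2\varepsilon)T'}$. By a volume count, the good half of the ellipsoid contains $N$ vectors $v$ with pairwise distances $\|Y_s(v-v')\|\ge5\theta$. We take the points $\xi+v$ as the centers of the children.

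By (8.2) and Lemma 8.1,
$$\rho_{\tau_j}(\xi,\xi+v)\le M\theta e^{-\varepsilon T'}+\theta/10\le\theta/2 .$$
Since $\rho_{\tau_{j+1}}\ge e^{\lambda T'/2}\rho_{\tau_j}$, every child is contained in its parent. At time $s$, the orbits of two distinct centers are at least $4\theta$ apart. Consequently,

$$\text{points of distinct nodes at level }j\text{ have }\|\Delta_u\|\ge2\theta\text{ for some }1\le u\le\tau_j.\tag{10.1}$$

**Counting.** Let $A_j$ be the number of alive nodes at level $j$. A child at level $j+1$ that is not alive meets $\mathcal R_t$ for some $t\in[\tau_{j+1},\tau_{j+2})$. This requires $t\ge2T$, and hence $j\ge199$.

Its ancestor at level $j-98$ lies in a $\rho_{t-T}$-ball of radius $\theta$, because $\tau_{j-98}\ge t-T$. By (10.1), a set of $\rho_t$-diameter at most $\theta$ meets at most one node at level $j+1$. Lemma 8.3(b) therefore gives
$$A_{j+1}\ge NA_j-T'e^{0.93\lambda Td}A_{j-98}.$$

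We claim that $A_{j+1}\ge NA_j/2$ for all $j$. If this holds at earlier levels, then $A_{j-98}\le(2/N)^{98}A_j$. The claim follows because
$$N^{99}\ge e^{0.98\lambda Td}\ge2^{99}T'e^{0.93\lambda Td}.$$

Thus $A_j\ge(N/2)^j$. By (10.1), the cube contains $(N/2)^j$ orbit segments of length $\tau_j$ that are $2\theta$-separated. Hence
$$h_{\rm top}(F)\ge\frac{\log(N/2)}{T'}\ge(\lambda-4\varepsilon)d\ge cn .$$

**Consequences.** The attractor $\mathcal A$ carries all the entropy, and $F$ is $3g$-Lipschitz. A cover of $\mathcal A$ at scale $h(3g)^{-t}$ therefore gives a $(t,h)$-spanning set. It follows that
$$h_{\rm top}(F)\le\underline{\dim}_{\rm B}(\mathcal A)\log(3g)\le n\log(3g).$$
This proves the upper bound on the entropy and the lower bound on the dimension.

By the variational principle [21], some ergodic measure has entropy at least $h_{\rm top}(F)/2$. By Ruelle's inequality [22], this entropy is at most the sum of the positive Lyapunov exponents of the measure. Each exponent is at most $\log(3g)$. After decreasing $c$, at least $cn$ of them are positive. ∎

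## References

[1] M. Seleznova, N. Dörnemann. Large powers of Ginibre matrices: singular-value statistics via eigenvalue traces. arXiv preprint (2026).

[2] M. Seleznova. How long does infinite width last? Signal propagation in long-range linear recurrences. arXiv:2605.05113 (2026).

[3] H. Sompolinsky, A. Crisanti, H.-J. Sommers. Chaos in random neural networks. *Phys. Rev. Lett.* 61 (1988).

[4] L. Molgedey, J. Schuchhardt, H. G. Schuster. Suppressing chaos in neural networks by noise. *Phys. Rev. Lett.* 69 (1992).

[5] B. Cessac, B. Doyon, M. Quoy, M. Samuelides. Mean-field equations, bifurcation map and route to chaos in discrete time neural networks. *Physica D* 74 (1994).

[6] O. Moynot, M. Samuelides. Large deviations and mean-field theory for asymmetric random recurrent neural networks. *Probab. Theory Relat. Fields* 123 (2002).

[7] G. Yang. Wide feedforward or recurrent neural networks of any architecture are Gaussian processes. *NeurIPS* 32 (2019).

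[8] R. Engelken, F. Wolf, L. F. Abbott. Lyapunov spectra of chaotic recurrent neural networks. *Phys. Rev. Research* 5, 043044 (2023).

[9] D. G. Clark. Lyapunov spectrum of random neural networks. arXiv:2610.12426 (2026).

[10] H. A. Wang, W. P. Dai. Full Lyapunov spectra of random neural networks, Part I: finite-time and asymptotic theory. arXiv:2610.14922 (2026).

[11] V. Chatziafratis, I. Panageas, C. Sanford, S. A. Stavroulakis. On scrambling phenomena for randomly initialized recurrent networks. *NeurIPS* 35 (2022).

[12] G. Reeves. Dimension-free bounds for generalized first-order methods via Gaussian coupling. arXiv:2508.10782 (2025).

[13] G. Li, Y. Wei. A non-asymptotic framework for approximate message passing in spiked models. arXiv:2208.03313 (2022).

[14] E. Bolthausen. An iterative construction of solutions of the TAP equations for the Sherrington–Kirkpatrick model. *Commun. Math. Phys.* 325 (2014).

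[15] M. Bayati, A. Montanari. The dynamics of message passing on dense graphs, with applications to compressed sensing. *IEEE Trans. Inf. Theory* 57 (2011).

[16] L. R. Welch. Lower bounds on the maximum cross correlation of signals. *IEEE Trans. Inf. Theory* 20 (1974).

[17] D. G. Clark. Linear equivalence of nonlinear recurrent neural networks. arXiv:2604.23489 (2026).

[18] N. Chernov, D. Dolgopyat. Brownian Brownian motion I. *Mem. Amer. Math. Soc.* 198 (2009).

[19] D. Badziahin, S. Velani. Multiplicatively badly approximable numbers and generalised Cantor sets. *Adv. Math.* 228 (2011).

[20] Z. D. Bai, Y. Q. Yin. Limiting behavior of the norm of products of random matrices and two problems of Geman–Hwang. *Probab. Theory Relat. Fields* 73 (1986).

[21] P. Walters. *An Introduction to Ergodic Theory.* Springer (1982).

[22] D. Ruelle. An inequality for the entropy of differentiable maps. *Bol. Soc. Brasil. Mat.* 9 (1978).
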